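\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title{Anderson transition for non-Hermitian random band matrices of fixed width in dimensions two and higher}
\author{Claude}
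\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-Hermitian block band matrices obtained by placing a $W\times W$ deformed complex Ginibre matrix at each site of a $d$-dimensional torus and coupling the sites by Gaussian blocks with exponentially decaying variances. The width $W$ stays fixed while the volume tends to infinity. For every $d\ge2$ and large $W$ we prove that there are extended states throughout the bulk. The correlator of the spectral projections does not decay at all if $d\ge3$, and it decays at most as a small power of the distance if $d=2$. For the same $W$ and weak coupling it decays exponentially. Thus the model has a localization--delocalization transition, and has it already in two dimensions.
\end{abstract}

\section{Introduction}
Let $\Lambda=(\ZZ/L\ZZ)^d$ be the discrete torus with the sup-distance $|x-y|$. Attach $W$ indices to each site, write $x_i$ for the site of the index $i$, and put $N=WL^d$. We study the $N\times N$ matrices
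\begin{equation}\label{H}
H=I_\Lambda\otimes A_0+H_0,
\end{equation}
where $A_0$ is an arbitrary deterministic $W\times W$ matrix and $H_0$ has independent complex Gaussian entries with
\[
\E[h^{(0)}_{ij}]=0,\qquad \E[(h^{(0)}_{ij})^2]=0,\qquad \E[|h^{(0)}_{ij}|^2]=S_{ij}:=W^{-1}J(x_i-x_j).
\]
The main example of the profile $J$ is the exponentially decaying kernel
\begin{equation}\label{Jg}
J_g=(1-g\Delta)^{-1},\qquad g>0,
\end{equation}
where $\Delta$ is the nearest neighbour Laplacian on $\Lambda$.

For $L=1$, (\ref{H}) is the deformed Ginibre ensemble. Afanasiev, M.~Shcherbina and T.~Shcherbina \cite{ASS} proved bulk universality of its second correlation function for general $A_0$. Maltsev and Osman \cite{MO} treated all correlation functions for deformations obeying a local law. These are mean-field results. Once there is a lattice, the basic question is whether the eigenstates spread over it, as they must for mean-field behaviour to survive, or become localized.

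In dimension one this question is now well understood. M.~Shcherbina and T.~Shcherbina \cite{SS1,SS2} found a crossover at $W\sim\sqrt N$ for the characteristic polynomials. Han \cite{Han} proved, for a block tridiagonal Gaussian model, that both the eigenvectors and the local eigenvalue statistics undergo a transition at this scale. In particular, a fixed width always gives localization in that model.

In higher dimensions one expects a phase transition at \emph{fixed} $W$. The Hermitization of $H-z$ is an operator of the chiral unitary class at zero energy, see \cite{LXKOS}. Gade and Wegner \cite{GW} found that the perturbative localization corrections vanish in this class. A transition is therefore predicted not only for $d\ge3$, but also for $d=2$, see \cite{KOPM} and the numerical work \cite{KGM,LXKOS}. It is different from the Hatano--Nelson transition \cite{HN}, which is driven by a drift. We know of no rigorous result on the extended side for non-Hermitian band matrices of fixed width in any dimension.

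More is known in the Hermitian case. Band matrices are delocalized when the width grows as a suitable power of the volume \cite{YY,DYYY2,DYYY3}. For the Anderson model, the recent preprints \cite{OA1,OA2} establish absolutely continuous spectrum at weak disorder for $d\ge3$ and pure point spectrum at every disorder for $d=2$. So the two-dimensional prediction for (\ref{H}) is opposite to what happens in the Anderson model.

In this paper we prove that the transition exists for all $d\ge2$. Fix $\kappa\ge1$ and $\delta\in(0,1)$.

\textit{Assumptions (A1)--(A3)}:
\begin{enumerate}
\item[(A1)] $J(x)=J(-x)>0$, $\ \sum_xJ(x)=1$, and $\sum_x|x|J(x)\le\kappa$.
\item[(A2)] $J(x')\le\kappa J(x)$ whenever $|x-x'|=1$.
\item[(A3)] The spectral parameter $z$ belongs to
\[
D_\delta=\Big\{z\in\CC:\ W^{-1}\Tr\big((A_0-z)(A_0-z)^*+\delta\big)^{-1}\ge1+\delta\Big\}.
\]
\end{enumerate}
The profile (\ref{Jg}) is the law of a simple random walk stopped at a geometric time with mean $2dg$, and $(1+2dg)J_g(x)\ge gJ_g(x')$ for nearest neighbours. Hence it satisfies (A1)--(A2) with $\kappa=\kappa(d,g)$. Assumption (A3) is the bulk condition of \cite{ASS}. For $A_0=0$ the set $D_\delta$ contains the disc $|z|^2\le1-2\delta$. Note that (A1)--(A2) imply $J(0)\ge c(d,\kappa)>0$, and (A3) implies $|z|\le\|A_0\|+1$.

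To treat all dimensions together, we use the convention
\[
\varepsilon=0\quad\text{if } d\ge3,\qquad\qquad \varepsilon\in(0,1)\text{ is arbitrary}\quad\text{if }d=2.
\]
The constants $c,C>0$ in the theorems may depend on $d,\kappa,\delta,\varepsilon,W,\|A_0\|$, but never on $L$.

\begin{theorem}\label{t:1}
Let $d\ge2$. There are $W_0,L_0$, depending only on $d,\kappa,\delta,\varepsilon$, such that under (A1)--(A3), for $W\ge W_0$, $L\ge L_0$ and all $i,j$, the resolvent $G=(H-z)^{-1}$ satisfies
\begin{equation}\label{main}
\E\,\bigg|\log\Big|\frac{G_{ij}G_{ji}}{G_{ii}G_{jj}}\Big|\bigg|\le C+\varepsilon\log(1+|x_i-x_j|).
\end{equation}
\end{theorem}

The diagonal entries of $G$ are of order one (Lemma \ref{l:diag}). So for $d\ge3$ the product $G_{ij}G_{ji}$ is of order one at all distances.

We now turn to the eigenvectors. Almost surely every eigenvalue $\lambda$ of $H$ is simple. Let $P^\lambda$ be its spectral projection. Then $P^\lambda_{ii}$ is the product of the $i$th components of the left and right eigenvectors, normalized so that $\sum_iP^\lambda_{ii}=1$. Unlike either factor, this product does not change when $H$ is conjugated by a diagonal matrix. Define the density of the eigenstate and its inverse participation ratio by
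\[
\mu_\lambda(i)=\frac{|P^\lambda_{ii}|}{\sum_k|P^\lambda_{kk}|},\qquad I(\lambda)=\sum_i\mu_\lambda(i)^2\in[N^{-1},1].
\]
For a Borel set $B\subset\CC$ of area $|B|$, define the eigenfunction correlator
\[
Q_B(i,j)=\E\sum_{\lambda\in B}|P^\lambda_{ii}P^\lambda_{jj}|=\E\sum_{\lambda\in B}|P^\lambda_{ij}P^\lambda_{ji}|.
\]

\begin{theorem}\label{t:2}
Let $d\ge2$. There are $W_0,L_0$, depending only on $d,\kappa,\delta,\varepsilon$, such that under (A1)--(A2), for $W\ge W_0$, $L\ge L_0$ and every Borel set $B\subset D_\delta$,
\begin{gather}
Q_B(i,j)\ge c|B|\,(1+|x_i-x_j|)^{-\varepsilon}\quad\text{for all }i,j,\label{t2.1}\\
\E\,\#\big\{\lambda\in B:\ I(\lambda)\le CN^{-1+\varepsilon},\ \ \|P^\lambda\|^2\ge c|B|N^{1-\varepsilon}\big\}\ge c|B|N.\label{t2.2}
\end{gather}
If $d\ge3$, then in addition
\begin{equation}\label{t2.3}
\lim_{L\to\infty}N^{-1}\,\E\sum_{\lambda\in D_\delta}I(\lambda)=0.
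\end{equation}
\end{theorem}

Thus for $d\ge3$ a positive fraction of the states in every part of the bulk have $I(\lambda)$ of the smallest possible order. Their overlaps $\|P^\lambda\|^2$ are at least of order $N$, which is the order found for the Ginibre ensemble in \cite{CM}. By (\ref{t2.3}), the fraction of localized bulk states tends to zero.

The other phase is much easier and follows from the fractional moment method \cite{AM}.

\begin{theorem}\label{t:3}
For all $d,W\ge1$ there is $g_0(d,W)>0$ such that for $J=J_g$ with $g\le g_0$, every Borel set $B\subset\CC$ and all $t\in(0,1)$,
\[
Q_B(i,j)\le C|B|e^{-|x_i-x_j|},\qquad \E\,\#\{\lambda\in B:I(\lambda)\le t\}\le C|B|N\exp\{-ct^{-1/d}\}.
\]
\end{theorem}

Take any $d\ge2$ and one fixed large $W$. Then the model (\ref{H})--(\ref{Jg}) has extended states at $g=1$ and is localized for small $g$.

Our results concern the spectral projections. We do not prove that the right and left eigenvectors are flat separately, and we do not identify the local eigenvalue statistics. Assumption (A2) allows exponential decay but excludes profiles of finite range.

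The proof of Theorem \ref{t:1} uses neither a local law nor a saddle-point expansion. In Section \ref{s:2} we bound the left-hand side of (\ref{main}) by a Dirichlet integral on the projective space. Its weight is a product of closed positive forms, one for each row of $H-z$. In Section \ref{s:3} we show that in the bulk this product can be written as an average of products in which some rows are shared at random between neighbouring boxes.

The Dirichlet integral is the second difference of an energy when one row is moved from $x_i$ to $x_j$ along a path. The random sharing lets us replace the path, exactly in law, by a spread-out real flow. This is proved in Section \ref{s:4}. The energy is semiconvex, so the second difference is bounded by the squared norm of the flow, which is of the order of the effective resistance. Section \ref{s:5} puts these steps together and proves the three theorems.

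Several ideas are borrowed. Expected zero currents are used as in \cite{EK,SZ}, and the energy is the mixed Monge--Amp\`ere energy of pluripotential theory, see \cite{BB}. Trading an integer shift for a real one is a form of the statistical tilt symmetry of \cite{SVBO}. Hiding a defect in the noise along paths is close in spirit to \cite{PS,GS}. The scale-by-scale removal of defects goes back to \cite{FS1,FS2}.

\section{Integral representation}\label{s:2}
This section reduces (\ref{main}) to an estimate for a deterministic integral. We first collect the facts about positive forms which will be needed. A general reference is \cite{Dem}.

\subsection{Positive forms: basic formulas}
Let $\PP$ be the projective space of $\CC^N$. Put
\[
dd^c=\frac{\ii}{2\pi}\partial\bar\partial,\qquad \{\psi,\psi'\}=\frac{\ii}{2\pi}\partial\psi\wedge\bar\partial\psi',\qquad f_*(v)=\log\|v\|^2,\qquad\omega_*=dd^cf_*.
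\]
All forms below are smooth. We call an $(m,m)$-form \emph{positive} if at each point it is a nonnegative combination of products of nonnegative $(1,1)$-forms. Inequalities between forms are understood in this sense, so they may be multiplied by positive forms.

The \emph{mass} of a closed $(m,m)$-form $T$ is $\int_\PP T\wedge\omega_*^{N-1-m}$. The form $T$ is cohomologous to its mass times $\omega_*^m$, so the mass is multiplicative. A \emph{unit form} is a closed positive form of mass one. Products of unit forms, of total bidegree at most $(N-1,N-1)$, are unit forms.

A \emph{potential} is a smooth real function $f$ on $\CC^N\setminus\{0\}$ such that $f(cv)=f(v)+\log|c|^2$ and $\omega_f:=dd^cf\ge0$. Then $\omega_f$ is a unit form on $\PP$, and the difference of two potentials is a function on $\PP$.

For a unit form $\Omega$ of bidegree $(N-2,N-2)$ define the Dirichlet integral
\[
\cD_\Omega(\psi)=\int_\PP\{\psi,\psi\}\wedge\Omega.
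\]
It is a nonnegative quadratic form in $\psi$ and is linear in $\Omega$. For potentials $f,f'$, Stokes' formula gives
\begin{equation}\label{D}
\cD_\Omega(f-f')=\int_\PP(f-f')(\omega_{f'}-\omega_f)\wedge\Omega\le2\sup|f-f'|.
\end{equation}

\begin{lemma}\label{l:comp}
Let $\sigma,\sigma'$ be positive definite Hermitian forms with $a^{-1}\sigma\le\sigma'\le a\sigma$. Put $f=\log\sigma$, $f'=\log\sigma'$ and $\psi=f'-f$. Then $\omega_f$ is strictly positive, and
\[
|\psi|\le\log a,\qquad\omega_{f'}\le a^2\omega_f,\qquad\{\psi,\psi\}\le a^2\omega_f.
\]
\end{lemma}
\begin{proof}
The complex Hessian of $f$ at $v$ in the direction $w$ equals $\min_{c\in\CC}\sigma(w-cv)/\sigma(v)$. This gives all the claims except the last. For the last one we may take $w$ to be $\sigma$-orthogonal to $v$. Then
\[
|\partial\psi(w)|^2=\frac{|\sigma'(w,v)|^2}{\sigma'(v)^2}\le\frac{\sigma'(w)}{\sigma'(v)}\le a^2\frac{\sigma(w)}{\sigma(v)}.\qedhere
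\]
\end{proof}

We say that $\Xi$ is \emph{divisible} by $P$ at a point if at this point $\Xi=P\wedge T$ for some positive $T$.

\begin{lemma}\label{l:div}
Let $P$ be a product of closed strictly positive $(1,1)$-forms. Let $\Xi$ be a closed $(m,m)$-form on an open set $U\subset\PP$, with $2m\le N-1$. If $\Xi$ is divisible by $P$ at every point of $U$, then $\Xi=P\wedge T$ with a smooth closed positive form $T$ on $U$.
\end{lemma}
\begin{proof}
By the Lefschetz lemma of linear algebra, multiplication by a strictly positive $(1,1)$-form is injective on forms of degree less than $\dim_\CC\PP=N-1$. So the pointwise quotient $T$ is unique and smooth. For the same reason, $P\wedge dT=d\Xi=0$ implies $dT=0$.
\end{proof}

Let $T$ be a unit form of bidegree $(N-r,N-r)$. The \emph{energy} of the potentials $f_1,\dots,f_r$ is
\[
\cE_T(f_1,\dots,f_r)=\sum_{k=1}^r\int_\PP(f_k-f_*)\,\omega_{f_1}\wedge\dots\wedge\omega_{f_{k-1}}\wedge\omega_*^{r-k}\wedge T.
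\]
By Stokes' formula it does not change when two adjacent arguments are exchanged, so it is symmetric. Let $\Omega_k$ be the product of $T$ and all $\omega_{f_m}$ with $m\ne k$. Define $\Omega_{kl}$ in the same way with $m\ne k,l$. Putting $f_k$ in the last place, we see that replacing $f_k$ by $f_k+\psi$ adds $\int\psi\,\Omega_k$ to the energy. Together with (\ref{D}) this gives
\begin{equation}\label{second}
2\cE_T(f,f',f_3,\dots)-\cE_T(f,f,f_3,\dots)-\cE_T(f',f',f_3,\dots)=\cD_{\Omega_{12}}(f-f').
\end{equation}

\begin{lemma}\label{l:conv}
Let $f_k=f_k^0+a_k(s)\psi_k$ be potentials, where $a_k$ are smooth real functions of $s$. Suppose that $|\psi_k|\le C_0$ and $\{\psi_k,\psi_k\}\le C_0\,\omega_{f_k}$. Then
\[
\frac{d^2}{ds^2}\cE_T(f_1,\dots,f_r)\ge-C_0\sum_k\big(\dot a_k^2+|\ddot a_k|\big).
\]
\end{lemma}
\begin{proof}
The energy is affine in each argument. So, by Stokes' formula, its second derivative equals
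\[
\sum_k\ddot a_k\int\psi_k\,\Omega_k-\sum_{k\ne l}\dot a_k\dot a_l\int\{\psi_k,\psi_l\}\wedge\Omega_{kl}.
\]
The first sum is at least $-C_0\sum|\ddot a_k|$. To bound the second, add a complex coordinate $t$. By the assumption on $\{\psi_k,\psi_k\}$, the forms
\[
\omega_{f_k}+\frac{\ii}{2\pi}\Big(\dot a_k\,\partial\psi_k\wedge d\bar t+\dot a_k\,dt\wedge\bar\partial\psi_k+C_0\dot a_k^2\,dt\wedge d\bar t\Big)
\]
are nonnegative on $\PP\times\CC$. Hence their product with $T$ is a nonnegative form of top degree. This product equals
\[
\Big(C_0\sum_k\dot a_k^2\,\Omega_k-\sum_{k\ne l}\dot a_k\dot a_l\{\psi_k,\psi_l\}\wedge\Omega_{kl}\Big)\wedge\frac{\ii}{2\pi}dt\wedge d\bar t.
\]
Integrate the bracket over $\PP$ and use $\int\Omega_k=1$.
\end{proof}

\subsection{Derivation of the integral bound}
Put $K=H-z$ and denote its rows by $K_k$. For $v=(v_y)_{y\in\Lambda}\in\CC^N$ set
\[
\sigma_x(v)=W^{-1}\sum_yJ(x-y)\|v_y\|^2,\qquad f_x=\log\sigma_x,\qquad\omega_x=dd^cf_x.
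\]
By (A2),
\begin{equation}\label{comp}
\sigma_y\le\kappa^{|x-y|}\sigma_x.
\end{equation}
If $x_k=x$, then $K_kv$ is a complex Gaussian variable with variance $\sigma_x(v)$. Its mean involves only $v_x$, and $J(0)\ge c$. Therefore
\begin{equation}\label{mean}
|\E K_kv|^2\le C\sigma_x(v),\qquad \E\big|\log|K_kv|^2-f_x(v)\big|\le C.
\end{equation}

Fix $i\ne j$, since (\ref{main}) is trivial for $i=j$. Almost surely the equations $K_kv=0$, $k\ne i,j$, define a projective line $\cL\subset\PP$. At each site, multiply these rows from the left by a deterministic unitary matrix. This changes neither $\cL$ nor the law of the centred part of the rows. By the singular value decomposition we can arrange that the new rows $K'_k$ at a site $x$ satisfy
\[
|\E K'_kv|=s_k|\langle v_x,w_k\rangle|
\]
with orthonormal vectors $w_k\in\CC^W$. At most two rows are missing at $x$. So (A3) and eigenvalue interlacing give
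\begin{equation}\label{trace}
\sum_{k\ne i,j:\ x_k=x}(s_k^2+\delta)^{-1}\ge(1+\delta)W-2/\delta.
\end{equation}

Put $t_k(v)=s_k^2|\langle v_x,w_k\rangle|^2/\sigma_x(v)$, and let $\eta_k$ be independent exponential variables with mean one. Averaging over the phase of the Gaussian part of $K_k'v$ with Jensen's formula, we get
\begin{equation}\label{F}
F_k(v):=\E\log|K'_kv|^2=f_x(v)+\E\log\max\{t_k(v),\eta_k\}.
\end{equation}
The function $t\mapsto\E\log\max\{t,\eta_k\}$ has derivative $(1-e^{-t})/t$, so it is smooth on $[0,\infty)$. Thus $F_k$ is a potential. Define the unit forms
\begin{equation}\label{Omega}
\theta_k=dd^cF_k,\qquad\Omega=\bigwedge_{k\ne i,j}\theta_k.
\end{equation}

\begin{proposition}\label{p:repr}
With $x=x_i$, $y=x_j$ and $\Omega$ of (\ref{Omega}),
\[
2\,\E\,\bigg|\log\Big|\frac{G_{ij}G_{ji}}{G_{ii}G_{jj}}\Big|\bigg|\le\cD_\Omega(f_x-f_y)+C.
\]
\end{proposition}
\begin{proof}
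Put $\psi=f_x-f_y$. The line $\cL$ is spanned by $Ge_i$ and $Ge_j$. The vectors
\[
a=G_{ij}Ge_i-G_{ii}Ge_j,\qquad b=G_{jj}Ge_i-G_{ji}Ge_j
\]
represent the points of $\cL$ with $a_i=0$ and $b_j=0$. These points are determined by $\cL$, so they are independent of $K_i$ and $K_j$. Moreover,
\[
\frac{G_{ij}G_{ji}}{G_{ii}G_{jj}}=\frac{(K_ia)(K_jb)}{(K_ja)(K_ib)}.
\]
Condition on $\cL$ and apply (\ref{mean}) four times. The left-hand side of the proposition is then at most $\E|\psi(a)-\psi(b)|+C$.

On the plane corresponding to $\cL$ choose coordinates with $\sigma_y=|\zeta_1|^2+|\zeta_2|^2$ and $\sigma_x=m_1|\zeta_1|^2+m_2|\zeta_2|^2$, where $m_1\ge m_2$. Under $\omega_y|_\cL$ the ratio $|\zeta_1|^2/\sigma_y$ is uniform on $[0,1]$. Since $\psi\ge\log m_1+\log(|\zeta_1|^2/\sigma_y)$, we get $\int_\cL\psi\,\omega_y\ge\max_\cL\psi-1$. By symmetry $\int_\cL\psi\,\omega_x\le\min_\cL\psi+1$. Hence
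\[
|\psi(a)-\psi(b)|\le2+\int_\cL\psi\,(\omega_y-\omega_x)=2+\int_\cL\{\psi,\psi\}.
\]

Finally, let $Y\subset\PP$ be a fixed projective subspace and $\beta$ a smooth form of the appropriate degree. The Poincar\'e--Lelong formula on $Y$ and Fubini's theorem give
\[
\E\int_{Y\cap\{K'_kv=0\}}\beta=\int_Y\beta\wedge\theta_k.
\]
Applying this to the independent rows one at a time, we obtain $\E\int_\cL\{\psi,\psi\}=\cD_\Omega(\psi)$.
\end{proof}

\section{Factorization of the weight}\label{s:3}
We now extract from $\Omega$ factors which are symmetric between neighbouring boxes. This is the only step where the trace inequality in (A3) is used. In Sections \ref{s:3} and \ref{s:4} no constant depends on $W$, $A_0$ or $L$.

Let $R=\lceil5d\kappa/\delta\rceil$ and $L\ge L_0:=6R$. Cut $\ZZ/L\ZZ$ into $n\ge3$ arcs with lengths between $R$ and $2R$. This cuts $\Lambda$ into boxes $\Lambda_b$, indexed by $b\in\TT=(\ZZ/n\ZZ)^d$, with $2W|\Lambda_b|\le N-1$. Choose one site in each box, and write $f_b,\omega_b$ for its potential and form. Orient each nearest neighbour edge $e=(e^-,e^+)$ of $\TT$ in the positive coordinate direction, and put
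\[
\alpha_e=\tfrac12(\omega_{e^-}+\omega_{e^+}),\qquad\Xi_x=\bigwedge_{k\ne i,j:\ x_k=x}\theta_k.
\]

\begin{proposition}\label{p:fact}
For every integer $M\ge1$ and every $p\in(0,1)$ there is $W_0=W_0(M,p,d,\kappa,\delta)$ such that for $W\ge W_0$ and each $b\in\TT$
\begin{equation}\label{fact}
\bigwedge_{x\in\Lambda_b}\Xi_x=(1-p)\,T_b\wedge\bigwedge_{e:\,e^-=b}\alpha_e^M+p\,T'_b
\end{equation}
with some unit forms $T_b,T_b'$.
\end{proposition}

\begin{proof}
Define
\[
\tau_x(v)=\frac{\|v_x\|^2}{W\sigma_x(v)},\qquad U_x=\{\tau_x<1+\delta/2\},\qquad U'_x=\{\tau_x\le1+\delta/4\}.
\]
We claim that
\begin{equation}\label{cover}
\bigcup_{x\in\Lambda_b}U'_x=\PP.
\end{equation}
If $v_x=0$ for some $x\in\Lambda_b$, then $v\in U'_x$. Otherwise the symmetry of $J$ and the inequality $t+t^{-1}\ge2$ give
\[
\sum_{x\in\Lambda_b}\frac1{\tau_x}\ge\sum_{x,y\in\Lambda_b}J(x-y)\frac{\|v_y\|^2}{\|v_x\|^2}\ge\sum_{x,y\in\Lambda_b}J(x-y)\ge|\Lambda_b|\Big(1-\frac{d\kappa}R\Big)\ge\frac{|\Lambda_b|}{1+\delta/4}.
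\]
This proves (\ref{cover}). We use two lemmas, whose proofs are postponed to the end of the section.

\begin{lemma}\label{l:bulk}
Let $m\ge1$, $p'>0$ and $W\ge W_0(m,p',\delta)$. Then $\Xi_x$ is a finite convex combination of unit forms, in which the forms divisible by $\omega_x^m$ at every point of $U_x$ have total weight at least $1-p'$.
\end{lemma}

\begin{lemma}\label{l:cut}
For every $p'\in(0,1)$ there is $m_0=m_0(p',d,\kappa,\delta)$ with the following property. For $x\in\Lambda_b$ and $e^-=b$ there is a closed form $\Theta_{x,e}$ such that
\[
(1-p')\,\omega_x^{m_0}\le\Theta_{x,e}\le(1+p')\,\omega_x^{m_0}.
\]
It equals $\omega_x^{m_0}$ outside a compact subset of $U_x$, and it is divisible by $\alpha_e$ at every point of $U_x'$.
\end{lemma}

Take a small $p'$ and apply Lemma \ref{l:bulk} with $m=dMm_0$ at each $x\in\Lambda_b$. Consider a term $\tilde\Xi=\bigwedge_{x\in\Lambda_b}\tilde\Xi_x$ of the resulting convex combination in which every factor has the divisibility property. Such terms have total weight at least $1-(2R)^dp'$.

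By Lemma \ref{l:div}, $\tilde\Xi_x=\omega_x^m\wedge T_x$ on $U_x$, with $T_x$ closed and positive there. Put
\[
\hat\Xi_x=T_x\wedge\bigwedge_{e^-=b}\Theta_{x,e}^M\quad\text{on }U_x,\qquad\hat\Xi_x=\tilde\Xi_x\quad\text{outside }U_x.
\]
The first expression equals $\tilde\Xi_x$ outside a compact subset of $U_x$, so $\hat\Xi_x$ is smooth and closed on $\PP$. With $k=dM(2R)^d$, the product $\hat\Xi=\bigwedge_{x\in\Lambda_b}\hat\Xi_x$ satisfies
\[
(1-p')^k\,\tilde\Xi\le\hat\Xi\le(1+p')^k\,\tilde\Xi.
\]
The form $\hat\Xi_x$ is divisible by $P=\bigwedge_{e^-=b}\alpha_e^M$ on $U_x'$. By (\ref{cover}), $\hat\Xi$ is divisible by $P$ at every point of $\PP$. A second application of Lemma \ref{l:div} gives $\hat\Xi=P\wedge T$ with $T$ closed and positive on all of $\PP$.

Thus $\tilde\Xi\ge(1+p')^{-k}P\wedge T$, and the right-hand side has mass at least $((1-p')/(1+p'))^k$. Sum over the terms and take $p'=p'(M,p,d,R)$ small. We find that the left-hand side of (\ref{fact}) is at least $(1-p)P\wedge T_b$ for some unit form $T_b$. The difference is closed and positive and has mass $p$.
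\end{proof}

\begin{proof}[Proof of Lemma \ref{l:bulk}]
Let $\delta'=\delta/10$. Take a smooth $\varphi\ge0$ supported in $[0,2]$ with $\sum_{\nu\in\ZZ}\varphi(t-\nu)=1$. Independently for each row $k\ne i,j$ at $x$, give $\eta_k$ an integer label $\nu_k$ with $\Prob\{\nu_k=\nu\mid\eta_k\}=\varphi(\eta_k/\delta'-\nu)$. Then $\eta_k-2\delta'\le\delta'\nu_k\le\eta_k$. Set
\[
\tilde F_k=f_x+\E\big[\log\max\{t_k,\eta_k\}\,\big|\,\nu_k\big].
\]
This is an average of maxima of plurisubharmonic functions. It is smooth, since $\Prob\{\eta_k<t\mid\nu_k\}/t$ is smooth on $[0,\infty)$. So $\tilde F_k$ is a potential, and $dd^c\tilde F_k=\omega_x$ on the open set $\{t_k<\delta'\nu_k\}$. As $t_k$ is bounded, $dd^c\tilde F_k$ takes only finitely many values. By (\ref{F}) and independence, $\Xi_x=\E\bigwedge_kdd^c\tilde F_k$.

It remains to show that, with probability at least $1-p'$, every $v\in U_x$ has at least $m$ indices with $t_k(v)<\delta'\nu_k$. Put $c_k=(s_k^2+\delta)^{-1}\le\delta^{-1}$. For $v\in U_x$, Bessel's inequality gives $\sum_kc_kt_k\le W\tau_x<(1+\delta/2)W$. So if some $v\in U_x$ has fewer than $m$ such indices, then
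\[
\sum_kc_k(\eta_k-2\delta')-m\delta^{-1}\max_k\eta_k<(1+\delta/2)W.
\]
By (\ref{trace}), the sum has mean at least $(1+3\delta/5)W-2/\delta$. Its variance is at most $W/\delta^2$, and $\E\max_k\eta_k\le1+\log W$. Hence the probability of this event tends to zero as $W\to\infty$, at a rate depending only on $m$ and $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cut}]
Write $\omega=\omega_x$, $\alpha=\alpha_e$ and $\psi=f_x-(f_{e^-}+f_{e^+})/2$, so that $dd^c\psi=\omega-\alpha$. By (\ref{comp}) and Lemma \ref{l:comp}, $c\omega\le\alpha\le c^{-1}\omega$ for some $c\in(0,1)$. So the closed form $\rho=\omega-c\alpha$ satisfies $0\le\rho\le(1-c^2)\omega$.

Let $\chi$ be a smooth function which equals one near $[0,1+\delta/4]$ and vanishes on $[1+\delta/3,\infty)$. Note that $1+\tau_x$ is the ratio of the Hermitian form $\sigma_x+W^{-1}\|v_x\|^2\le(1+J(0)^{-1})\sigma_x$ to $\sigma_x$. Hence, by Lemma \ref{l:comp}, both $u=\psi$ and $u=\log(1+\tau_x)$ satisfy
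\[
|u|\le C,\qquad\{u,u\}\le C\omega,\qquad\pm dd^cu\le C\omega.
\]
The chain rule then gives $\pm dd^c(\chi(\tau_x)\psi)\le C\omega$. Put
\[
\Theta_{x,e}=\omega^{m_0}-dd^c(\chi(\tau_x)\psi)\wedge\rho^{m_0-1}.
\]
This form is closed, and $\pm(\Theta_{x,e}-\omega^{m_0})\le C(1-c^2)^{m_0-1}\omega^{m_0}\le p'\omega^{m_0}$ for large $m_0$. It equals $\omega^{m_0}$ where $\tau_x>1+\delta/3$. On $U'_x$ it equals
\[
\omega^{m_0}-(\omega-\alpha)\wedge\rho^{m_0-1}=\alpha\wedge\Big(\rho^{m_0-1}+c\sum_{l=0}^{m_0-2}\rho^l\wedge\omega^{m_0-1-l}\Big).\qedhere
\]
\end{proof}

\section{Multiscale analysis}\label{s:4}
This section is purely probabilistic. We work with chains of vertices, edges and plaquettes of $\TT$. Here $\partial$ is the boundary operator, $\partial e=e^+-e^-$, and $\|\cdot\|$ is the $\ell^2$ norm.

Let the vertices be \emph{bad} independently, each with probability at most $p$. A cell is \emph{good} if none of its vertices is bad, and a chain is good if it is supported on good cells. Let $\cZ$ be the group of good integer 1-cycles. Independently of the bad set, let
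\begin{equation}\label{u}
u=\zeta+\sum_\square U_\square\,\partial\square,
\end{equation}
where the sum runs over all plaquettes. The variables $U_\square$ are uniform on $[0,1]$, the variables $\zeta_e$ have density $V^{-1}\cos^2(\pi t/2V)$ on $[-V,V]$, and all of them are independent. Thus $|u_e|\le V+2d$.

\begin{proposition}\label{p:shift}
For $d\ge2$ there are $p,V,C>0$, depending only on $d$, with the following property. Let $b_1,b_2\in\TT$. On a suitable probability space there are a $\sigma$-algebra $\cG$, vertices $b_1',b_2'$, a good integer 1-chain $\gamma$ and a good real 1-chain $\phi$ such that:
\begin{enumerate}
\item[(i)] The bad set and $b_1',b_2',\gamma,\phi$ are $\cG$-measurable, and $\partial\gamma=\partial\phi=b_2'-b_1'$.
\item[(ii)] We have $u=u^0+X$, where $u^0$ is $\cG$-measurable and $X$ is a good cycle. Given $\cG$, the law of $X$ modulo $\cZ$ is invariant under translation by $\phi-\gamma$.
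\item[(iii)] We have $\E|b_1'-b_1|+\E|b_2'-b_2|\le C$. Moreover, $\E\|\phi\|^2\le C$ if $d\ge3$, and $\E\|\phi\|^2\le C\log(2+|b_1-b_2|)$ if $d=2$.
\end{enumerate}
\end{proposition}

Without bad vertices, $\gamma$ would be a path and $\phi$ essentially the electrical flow. We will push both out of cubes which surround the bad vertices. For $d\ge3$ the surface of a cube is simply connected, so the difference remains a combination of boundaries of good plaquettes. For $d=2$ it also winds around the cubes, and we use $\zeta$ to randomize these windings.

\begin{proof}
\textit{Step 1. Islands and cubes.}
Take $\ell_0=\ell_0(d)$ large, and put $\ell_{k+1}=\ell_k^{3/2}$ and $R_k=\lfloor\ell_{k+1}/100\rfloor$. Let $k_*$ be the least $k\ge0$ with $\ell_{k+1}>n$. Starting from the bad set $\cB_0$, we define sets $\cB_0\supset\dots\supset\cB_{k_*}$ and maps $\pi_0,\dots,\pi_{k_*-1}$ on 0-chains and 1-chains. We write $\Pi_k=\pi_0\circ\dots\circ\pi_{k-1}$, with $\Pi_0$ the identity.

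Let $k<k_*$. Call $b\in\cB_k$ \emph{isolated} if no $b'\in\cB_k$ satisfies $\ell_k<|b-b'|\le\ell_{k+1}/10$. The isolated points split into \emph{islands} of diameter at most $\ell_k$, at mutual distances greater than $\ell_{k+1}/10$. The \emph{centre} of an island is its first point in a fixed ordering of $\TT$. The cubes of radius $R_k$ around the centres are the \emph{cubes of level $k$}. They are disjoint.

The map $\pi_k$ sends each interior vertex of such a cube to a fixed corner of that cube. It sends each edge with an interior endpoint to a shortest path on the surface of the cube between the images of its endpoints, chosen by a fixed rule. All other vertices and edges stay in place. Then $\pi_k$ commutes with $\partial$, preserves integer chains, and satisfies $\|\pi_ke\|_1\le\ell_{k+1}^2$. It moves cells by at most $2R_k$, so $\Pi_k$ moves them by at most $\ell_k/25$.

If $d\ge3$, we obtain $\cB_{k+1}$ by removing all islands from $\cB_k$.

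Let $d=2$. Consider the radii $r=8^m\ell_k\le R_k/8$ with $m\ge1$. There are at least $c\log\ell_k$ of them. For each such $r$ and each $o\in\TT$ define a 2-chain and a cycle by
\[
h_{o,r}(\square)=\min\big\{1,(2-|\square-o|/r)_+\big\},\qquad\beta_{k,o,r}=\Pi_k\,\partial h_{o,r},
\]
where $|\square-o|$ is measured from the midpoint of $\square$. Note that $\|\partial h_{o,r}\|^2\le C$. For each triple $(k,o,r)$ toss an independent coin, located at $o$, which shows heads with probability $1-\pi V^{-1/2}$. The triple is \emph{admissible} if $\|\beta_{k,o,r}\|^2\le V$. It is \emph{successful} if, in addition, its coin shows heads. We obtain $\cB_{k+1}$ by removing from $\cB_k$ those islands whose centre $o$ has a successful triple $(k,o,r)$.

\textit{Step 2. Probability estimates.}
The construction is local. By induction on $k$, the event $\{b\in\cB_k\}$ and the chains $\Pi_ke$ for edges $e$ at $b$ are determined by the states of the vertices and the coins of levels less than $k$ within distance $\ell_k/3$ of $b$.

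Put $a=2d+13$ and $p=\ell_1^{-a}$. We claim that for large $V$, all $k\le k_*$ and every deterministic 1-chain $\xi$,
\begin{equation}\label{ind}
\Prob\{b\in\cB_k\}\le\ell_{k+1}^{-a},\qquad\E\|\Pi_k\xi\|^2\le2\|\xi\|^2.
\end{equation}
Both bounds are clear for $k=0$.

Suppose that the first bound holds at all levels below $k$. Let $m(e)$ be the largest $m\le k$ such that $e$ lies in a cube of level $m-1$, and let $m(e)=0$ if there is no such $m$. Then $\Pi_ke=\Pi_{m(e)}e$. For $m\ge1$ we have
\[
\Prob\{m(e)=m\}\le\ell_m^{d-a},\qquad\|\Pi_me\|_1\le(\ell_1\cdots\ell_m)^2\le\ell_m^6.
\]
If $\max\{m(e),m(e')\}=m\ge1$, the supports of $\Pi_ke$ and $\Pi_ke'$ can meet only when $e'$ is within distance $\ell_m/10$ of $e$. Hence
\[
\sum_{e'}\E|\langle\Pi_ke,\Pi_ke'\rangle|\le1+2d\sum_{m\ge1}\ell_m^{2d+12-a}\le2.
\]
The second bound at level $k$ follows by the Schur test. The same argument applied to a vertex gives $\E|\Pi_kb-b|\le1$.

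Now suppose that (\ref{ind}) holds at a level $k<k_*$, and let $b\in\cB_{k+1}$. One possibility is that $b$ and some $b'$ with $\ell_k<|b-b'|\le\ell_{k+1}/10$ both lie in $\cB_k$. These two events are independent by locality. The other possibility is that $d=2$ and some $o$ within distance $\ell_k$ of $b$ has no successful triple of level $k$. For fixed $o$, each triple fails with probability at most $CV^{-1/2}$, by (\ref{ind}) and Markov's inequality. Different radii fail independently, because the annuli carrying $\partial h_{o,r}$ are more than $\ell_k$ apart. Therefore
\[
\Prob\{b\in\cB_{k+1}\}\le\ell_{k+1}^{d-2a}+(3\ell_k)^2(CV^{-1/2})^{c\log\ell_k}\le\ell_{k+2}^{-a}
\]
for $V$ large, independently of $k$. Here we used $a>2d$. This proves (\ref{ind}).

\textit{Step 3. Supports.}
Call a cell \emph{$k$-free} if all its vertices are at distance at least $\ell_k$ from $\cB_k$. The definitions give two facts.
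\begin{itemize}
\item A cell of a cube of level $k$ at distance at least $2\ell_k$ from its centre is $k$-free.
\item A $(k+1)$-free cell with no vertex interior to a cube of level $k$ is $k$-free.
\end{itemize}
So $\pi_k$ maps $(k+1)$-free edges to chains of $k$-free edges. Consequently $\Pi_k$ maps $k$-free edges to good chains.

For $d=2$, call the cycle $\beta_{k,o,r}$ \emph{used} if $o$ is the centre of a cube of level $k$ and the triple is admissible. For $d\ge3$ there are no used cycles. Used cycles are good, since $\partial h_{o,r}$ is supported on $k$-free edges.

They also have pairwise disjoint supports. Within one level, this holds because the annuli are more than $\ell_k$ apart. A used cycle of level $m$ stays within distance $R_m/2$ of its centre. A cycle of a higher level lies in the range of $\Pi_m\pi_m$, so it stays at distance at least $R_m-\ell_m/25$ from that centre.

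\textit{Step 4. Uniform variables along the used cycles.}
Let $\beta$ be a deterministic chain with $\|\beta\|^2\le V$, and let $F$ be the joint density of the $\zeta_e$ on its support. Each $\zeta_e$ has Fisher information $\pi^2/V^2$. So the derivative of $F$ in the direction $\beta$ has $L^1$ norm at most $\pi\|\beta\|/V\le\pi V^{-1/2}$. Hence $F_-(\zeta)=\min_{0\le t\le1}F(\zeta+t\beta)$ satisfies
\[
\int F_-\ge1-\pi V^{-1/2},\qquad\int_0^1F_-(\zeta-t\beta)\,dt\le F(\zeta).
\]
Thus $F$ is a mixture of two laws. The first has weight $1-\pi V^{-1/2}$ and is the law of $\zeta'+U_\beta\beta$, where $\zeta'$ has density proportional to $F_-$ and $U_\beta$ is independent and uniform on $[0,1]$.

Given the bad set and all the coins, we sample $\zeta$ as follows. On the support of each used $\beta$ we take the first law if its coin shows heads, and the second law otherwise. On the other edges we take the original law. All these choices are independent.

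The used cycles of level $k$ depend only on the bad set and the coins of lower levels. So we may average over the coins level by level, from the top down. This shows that, given the bad set, the $\zeta_e$ are independent with the prescribed density. Take the $U_\square$ independent of everything so far. Then $u$ has the required joint law with the bad set.

Let $X_k$ be the sum of $U_\square\,\partial\square$ over the good plaquettes and of $U_\beta\beta$ over the successful used cycles of levels less than $k$. Let $\cS_k$ be the real span of the same cycles $\partial\square$ and $\beta$. Put $X=X_{k_*}$. Let $\cG$ be generated by all the variables of the construction except the uniform coefficients in $X$. Then $u^0=u-X$ is $\cG$-measurable, and given $\cG$ the coefficients in $X$ are independent and uniform.

\textit{Step 5. Invariance.}
We prove two statements by induction on $k$.
\begin{enumerate}
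\item[(a)] $\Pi_k\,\partial\square\in\cS_k$ for every $k$-free plaquette $\square$.
\item[(b)] Given $\cG$, the law of $X_k$ modulo $\cZ$ is invariant under all translations from $\cS_k$.
\end{enumerate}
For $k=0$, (a) is clear, and (b) holds because $\partial\square\in\cZ$ for good $\square$.

Assume both at level $k$. If $d=2$, let $\beta=\beta_{k,o,r}$ be a successful used cycle, and let $D$ be the sum of the plaquettes of its cube. The chain $h_{o,r}-D$ is supported on $k$-free plaquettes, and $\partial D$ on $k$-free edges. Hence
\begin{equation}\label{beta}
\beta-\Pi_k\,\partial D\in\cS_k,\qquad\Pi_k\,\partial D\in\cZ.
\end{equation}
Thus $\beta\in\cZ+\cS_k$. Adding $t\beta$ to $X_{k+1}$ replaces $U_\beta$ by the fractional part of $U_\beta+t$, which is again uniform, and adds an integer multiple of $\beta$. By (b), this multiple is absorbed by $X_k$, which is independent of $U_\beta$. This gives (b) at level $k+1$. For $d\ge3$ there is nothing to prove in (b).

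Let $\square$ be $(k+1)$-free. If it has no vertex interior to a cube of level $k$, then it is $k$-free and $\pi_k\partial\square=\partial\square$, so (a) applies. Otherwise $\pi_k\partial\square$ is a cycle on the surface of such a cube. The island of this cube has been removed, since $\square$ is far from $\cB_{k+1}$.

If $d\ge3$, this cycle is a combination of boundaries of plaquettes on the surface, and these are $k$-free. If $d=2$, it is a multiple of $\partial D$, and (\ref{beta}) applies to a successful cycle of this cube. In both cases $\Pi_k\pi_k\partial\square\in\cS_{k+1}$. This gives (a) at level $k+1$.

\textit{Step 6. The chains $\gamma$ and $\phi$.}
Let $\gamma_0$ be a shortest path from $b_1$ to $b_2$. Let $\phi_0$ be its projection onto the orthogonal complement of all the $\partial\square$. Then $\phi_0$ is the orthogonal sum of the unit electrical flow from $b_1$ to $b_2$ and a constant flow of squared norm at most $dn^{2-d}$. The usual bounds on the effective resistance of the torus give $\|\phi_0\|^2\le C$ for $d\ge3$, and $\|\phi_0\|^2\le C\log(2+|b_1-b_2|)$ for $d=2$.

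If $\cB_{k_*}=\emptyset$, then all cells are $k_*$-free. In this case put
\[
b_1'=\Pi_{k_*}b_1,\qquad b_2'=\Pi_{k_*}b_2,\qquad\gamma=\Pi_{k_*}\gamma_0,\qquad\phi=\Pi_{k_*}\phi_0.
\]
These chains are good by Step 3, and $\phi-\gamma\in\cS_{k_*}$ by (a). The event $\cB_{k_*}\ne\emptyset$ has probability at most $n^{d-a}$. On it put $b_1'=b_2'=b_1$ and $\gamma=\phi=0$. Now (i) holds by construction, (ii) follows from (b), and (iii) follows from Step 2.
\end{proof}

\section{Proof of the main results}\label{s:5}

\subsection{Proof of Theorem \ref{t:1}}
Take $p$ and $V$ from Proposition \ref{p:shift}. We choose an integer $q\ge1$ depending on $d,\kappa,\delta,\varepsilon$, then a large integer $M$, and then $W_0$ from Proposition \ref{p:fact} applied with $M$ and $p/2$. Until the final application of Proposition \ref{p:repr}, the constants $C$ depend only on $d,\kappa,\delta$.

\textit{Step 1. Sharing rows along an edge.}
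Let $\vartheta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. To an edge $e$ and a number $\xi\in[0,M-q]$ we assign a list of $M$ potentials. It contains $\lfloor\xi\rfloor$ copies of $f_{e^+}$, $M-q-\lfloor\xi\rfloor$ copies of $f_{e^-}$, and the $q$ \emph{mixed} potentials
\begin{equation}\label{mixed}
f_{e^-}+\vartheta\Big(\frac{\xi-\lfloor\xi\rfloor+l}{q}\Big)(f_{e^+}-f_{e^-}),\qquad l=0,\dots,q-1.
\end{equation}
When $\xi$ increases through an integer, the last mixed potential becomes a copy of $f_{e^+}$, and a copy of $f_{e^-}$ becomes the first mixed potential. So, up to order, the list depends smoothly on $\xi$.

Let $\Gamma_e(\xi)$ be the product of the corresponding $M$ forms. Expanding the products, we get
\[
\Gamma_e(\xi)=\sum_m\nu_\xi(m)\,\omega_{e^+}^m\wedge\omega_{e^-}^{M-m},\qquad\alpha_e^M=\sum_m\mathsf b(m)\,\omega_{e^+}^m\wedge\omega_{e^-}^{M-m},\qquad\mathsf b(m)=2^{-M}\binom Mm.
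\]
Here $\nu_\xi$ is the law of $\lfloor\xi\rfloor$ plus $q$ independent Bernoulli variables, whose means are the coefficients in (\ref{mixed}). It is defined for all real $\xi$, and $\nu_{\xi+k}(m)=\nu_\xi(m-k)$ for $k\in\ZZ$.

Put $V'=V+2d+q+1$. Define $\mathsf b_-(k)=\min_{|l|\le V'}\mathsf b(k+l)$ for $|k-M/2|\le M/4$, and $\mathsf b_-(k)=0$ otherwise. The ratios $\mathsf b(k+l)/\mathsf b(k)$ tend to one as $M\to\infty$, uniformly for $|k-M/2|\le M^{2/3}$ and $|l|\le V'$. So we can fix $M\ge4(V'+2d+1)$ such that
\[
p_M:=1-\sum_k\mathsf b_-(k)\le\frac p{2d}.
\]
For $|u_e|\le V+2d$ we have $\sum_k\mathsf b_-(k)\nu_{u_e}(m-k)\le\mathsf b(m)$ for every $m$. Therefore
\begin{equation}\label{edge}
\alpha_e^M=\sum_k\mathsf b_-(k)\,\Gamma_e(k+u_e)+p_M\,\Gamma_e'(u_e)
\end{equation}
with a unit form $\Gamma'_e(u_e)$. The weights in (\ref{edge}) do not depend on $u_e$.

Take $u$ as in (\ref{u}). Independently of $u$, choose at random one term of (\ref{fact}) for each $b$ and one term of (\ref{edge}) for each $e$, independently and according to their weights. Call $b$ bad if $T_b'$ is chosen, or if $\Gamma_e'$ is chosen for some $e$ with $e^-=b$. Then the vertices are bad independently, each with probability at most $p$. By multilinearity,
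\begin{equation}\label{mix}
\Omega=\E\,\tilde\Omega,\qquad\tilde\Omega=T\wedge\bigwedge_{e\text{ good}}\Gamma_e(\xi_e),\qquad\xi_e=k_e+u_e.
\end{equation}
Here $k_e$ is the index chosen in (\ref{edge}), and the unit form $T$ collects all other factors. It depends on $u$ only through the edges which are not good.

Let $x_i\in\Lambda_{b_1}$ and $x_j\in\Lambda_{b_2}$, and apply Proposition \ref{p:shift}. We take its construction conditionally independent of the chosen terms given the bad set, and we add the chosen terms to $\cG$. Then (ii) still holds, and $T$ and the $k_e$ are $\cG$-measurable.

\textit{Step 2. The energy as a function of the chain.}
For a good 1-chain $\xi'$, merge the lists of all good edges. Apart from the mixed potentials, $f_b$ then occurs
\[
N_b(\xi')=(M-q)\,\#\{e\text{ good}:e^-=b\}+(\partial\lfloor\xi'\rfloor)_b
\]
times. We use this formula and (\ref{mixed}) to \emph{define} the merged list whenever all $N_b(\xi')\ge0$. No bound on the individual values $\xi'_e$ is needed.

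Let $b$ be an endpoint of a good edge. Then $N_b(\xi)\ge M/4-V'\ge2d+1$, and
\[
|N_b(\xi')-N_b(\xi)|\le|(\partial(\xi'-\xi))_b|+2d.
\]
At the other vertices $N_b=0$. So the merged list is defined whenever $\max_b|(\partial(\xi'-\xi))_b|\le1$. For such $\xi'$ put
\[
\Psi(\xi')=\cE_T\big(f_{b_1'},\,f_{b_2'},\,\text{the merged list of }\xi'\big).
\]
This function is $\cG$-measurable, since $\partial\xi$ is. It has three properties.

First, it depends only on the fractional parts of $\xi'$ and on $\partial\lfloor\xi'\rfloor$. Hence it is $\cZ$-periodic.

Second, adding $\gamma$ to $\xi$ replaces one copy of $f_{b_1'}$ by $f_{b_2'}$, and subtracting $\gamma$ does the opposite. By (\ref{second}),
\begin{equation}\label{Psi1}
\cD_{\tilde\Omega}(f_{b_1'}-f_{b_2'})=2\Psi(\xi)-\Psi(\xi+\gamma)-\Psi(\xi-\gamma).
\end{equation}

Third, $s\mapsto\Psi(\xi+s\phi)$ is smooth on $[-1,1]$. At any given $s$, at most $q$ potentials of an edge $e$ are moving. Their coefficients satisfy $\dot a^2+|\ddot a|\le C\phi_e^2/q^2$. By (\ref{comp}) and Lemma \ref{l:comp}, Lemma \ref{l:conv} applies and gives
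\begin{equation}\label{Psi2}
2\Psi(\xi)-\Psi(\xi+\phi)-\Psi(\xi-\phi)\le Cq^{-1}\|\phi\|^2.
\end{equation}

\textit{Step 3. Conclusion.}
By periodicity and Proposition \ref{p:shift}(ii),
\[
\E[\Psi(\xi\pm\gamma)\mid\cG]=\E[\Psi(\xi\pm\phi)\mid\cG].
\]
So (\ref{Psi1}) and (\ref{Psi2}) give $\E\,\cD_{\tilde\Omega}(f_{b_1'}-f_{b_2'})\le Cq^{-1}\E\|\phi\|^2$. By (\ref{D}) and (\ref{comp}), $\cD_{\tilde\Omega}(f_{x_i}-f_{b_1'})\le C(1+|b_1-b_1'|)$, and the same holds at the other end. Using (\ref{mix}), the triangle inequality for $\cD_{\tilde\Omega}^{1/2}$ and Proposition \ref{p:shift}(iii), we arrive at
\[
\cD_\Omega(f_{x_i}-f_{x_j})=\E\,\cD_{\tilde\Omega}(f_{x_i}-f_{x_j})\le
\begin{cases}C,&d\ge3,\\ C+Cq^{-1}\log(1+|x_i-x_j|),&d=2.\end{cases}
\]
Take $q=1$ for $d\ge3$ and $q\ge C/\varepsilon$ for $d=2$. Proposition \ref{p:repr} now gives (\ref{main}). \qed

\subsection{Proof of Theorem \ref{t:2}}
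\textit{Step 1. Spectral averaging.}
We average over one diagonal entry. A related averaging is used in \cite{Han}. Let $\varrho_i$ be the Gaussian density of $H_{ii}$. By the Schur complement formula, the rational functions
\[
\hat h_i(z)=H_{ii}-\frac1{G_{ii}},\qquad Y_{ij}(z)=\frac{G_{ij}G_{ji}}{G_{ii}^2}
\]
do not depend on $H_{ii}$. Near an eigenvalue $\lambda$ we have $G=P^\lambda/(\lambda-z)+O(1)$. So the solutions of $\hat h_i(z)=H_{ii}$ are exactly the eigenvalues with $P^\lambda_{ii}\ne0$. At these points $\hat h_i'(\lambda)=1/P^\lambda_{ii}$ and $Y_{ij}(\lambda)=P^\lambda_{jj}/P^\lambda_{ii}$.

Let $\hat K_i(z)$ be the singular matrix obtained from $H-z$ by replacing $H_{ii}$ with $\hat h_i(z)$. For any measurable $\Phi\ge0$, the change of variables $H_{ii}=\hat h_i(z)$ gives
\begin{equation}\label{aver}
\E\sum_{\lambda\in B}|P^\lambda_{ii}|^2\,\Phi(\lambda,H-\lambda)=\int_B\E\big[\varrho_i(\hat h_i(z))\,\Phi(z,\hat K_i(z))\big]\,d^2z.
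\end{equation}
On the right-hand side, $\mu_\lambda(i)$ becomes $1/\Sigma_i$, where $\Sigma_i=\sum_j|Y_{ij}|$.

\textit{Step 2. Proof of (\ref{t2.1}) and (\ref{t2.3}).}
Apply Theorem \ref{t:1} with $\varepsilon/20$ in place of $\varepsilon$. Markov's inequality and Lemma \ref{l:diag} give, for $z\in D_\delta$,
\begin{equation}\label{Y}
\Prob\big\{|Y_{ij}|\ge c(1+|x_i-x_j|)^{-\varepsilon}\big\}\ge9/10.
\end{equation}
Let $E_i$ be the event that $|\hat h_i(z)|\le C$ and $|H_{ik}|\le C$ for all $k$ with $x_k=x_i$. By Lemma \ref{l:diag}, $\Prob\{E_i\}\ge9/10$ if $C$ is large. On $E_i$ we have $\varrho_i(\hat h_i)\ge c$. By (\ref{aver}),
\[
Q_B(i,j)=\int_B\E\big[\varrho_i(\hat h_i)|Y_{ij}|\big]\,d^2z,
\]
and (\ref{t2.1}) follows.

Let $d\ge3$. The same results show that $\Prob\{|Y_{ij}|<2/t\}\to0$ as $t\to\infty$, uniformly in $L,z,i,j$. If $\Sigma_i<N/t$, then $|Y_{ij}|<2/t$ for at least half of the indices $j$. So $\Prob\{\Sigma_i<N/t\}\to0$ uniformly as well. Since $\sum_k|P^\lambda_{kk}|\ge1$, we have $\mu_\lambda(i)\le|P^\lambda_{ii}|$, and therefore
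\[
I(\lambda)\le\frac tN+\sum_i|P^\lambda_{ii}|^2\,\mathbf 1\{\mu_\lambda(i)>t/N\}.
\]
By (\ref{aver}),
\[
N^{-1}\E\sum_{\lambda\in D_\delta}I(\lambda)\le\frac tN+C\sup_{i,\ z\in D_\delta}\Prob\{\Sigma_i<N/t\}.
\]
Let $L\to\infty$ and then $t\to\infty$ to get (\ref{t2.3}).

\textit{Step 3. Proof of (\ref{t2.2}).}
Put $w=\sum_i|P^\lambda_{ii}|^2$. Define a measure $\MM$ on pairs $(z,K)$ with $K$ singular by
\[
\int\Phi\,d\MM=N^{-1}\E\sum_{\lambda\in B}w\,\Phi(\lambda,H-\lambda).
\]
By (\ref{aver}), its total mass is at most $C|B|$.

Let $v'$ and $v$ be the left and right null vectors of $K$, so that $v'K=0$ and $Kv=0$. Normalize them so that the numbers $a_i=v_i'v_i$ satisfy $\sum_i|a_i|^2=1$. Then
\[
|a_i|^2=\frac{|P^\lambda_{ii}|^2}{w}=\frac{\mu_\lambda(i)^2}{I(\lambda)},\qquad\frac1w=\Big|\sum_ia_i\Big|^2.
\]
Put also $m_i=2WJ(0)^{-1}\sum_kK_{ik}\overline{(I_\Lambda\otimes A_0-z)_{ik}}$ and
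\[
Z=\sum_i|a_i|^2\,\mathbf 1\big\{\mu_\lambda(i)\le C_1N^{-1+\varepsilon},\ |m_i|\le C_1\big\}\in[0,1].
\]
By (\ref{Y}), with probability at least $4/5$ at least half of the $|Y_{ij}|$ exceed $cN^{-\varepsilon}$, and then $\Sigma_i\ge cN^{1-\varepsilon}/2$. On $E_i$ the value of $m_i$ at $\hat K_i(z)$ is bounded. So for large $C_1$, (\ref{aver}) gives $\int Z\,d\MM\ge c|B|$. It follows that the set $\mathcal A=\{Z\ge c_1\}$ has $\MM(\mathcal A)\ge c|B|$ for a small $c_1>0$. On $\mathcal A$ we have
\[
c_1I(\lambda)\le\sum_i\mu_\lambda(i)^2\,\mathbf 1\{\mu_\lambda(i)\le C_1N^{-1+\varepsilon}\}\le C_1N^{-1+\varepsilon}.
\]

It remains to remove the weight $w$. Multiply the $i$th row of $K$ by a phase $\epsilon_i$, for every $i$. This changes $a_i$ to $\bar\epsilon_ia_i$ and preserves $\mathcal A$.

For fixed $z$, the right-hand side of (\ref{aver}) is an integral over singular matrices, parametrized by the entries other than $K_{ii}$. The measure is Lebesgue measure in these entries times the Gaussian density of the whole matrix. The first factor is invariant under the phases. The second depends on them through $\prod_i\exp\Re(\epsilon_im_i)$. So under $\MM$, conditionally on $z$ and on the orbit of $K$, the phases are independent. Moreover, $\mathrm{Var}\,\epsilon_i\ge c$ whenever $|m_i|\le C_1$.

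On an orbit in $\mathcal A$, the conditional moments of $\Delta_0=\sum_i\bar\epsilon_ia_i$ therefore satisfy
\[
\E|\Delta_0|^2\ge|\E\Delta_0|^2+c,\qquad\E|\Delta_0|^4\le C(|\E\Delta_0|^2+1)^2.
\]
The Paley--Zygmund inequality gives $\MM(\mathcal A\cap\{w\le C_2\})\ge2c_2|B|$ for some $c_2,C_2>0$. There are only $N$ eigenvalues, so $\MM\{w<c_2|B|\}\le c_2|B|$. Hence the expected number of eigenvalues in $\mathcal A$ with $c_2|B|\le w\le C_2$ is at least $c_2|B|N/C_2$. For each of them, since $P^\lambda$ has rank one,
\[
\|P^\lambda\|^2\ge\Big(\sum_i|P^\lambda_{ii}|\Big)^2=\frac w{I(\lambda)}\ge c|B|N^{1-\varepsilon}.
\]
This proves (\ref{t2.2}). \qed

\subsection{Proof of Theorem \ref{t:3}}
Let $g\le1$. The random walk representation gives $J_g(0)\ge(1+2d)^{-1}$ and $J_g(x)\le(2dg)^{|x|}$. For $\Lambda'\subset\Lambda$, let $G^{\Lambda'}_{xy}$ be the $W\times W$ blocks of the resolvent of $H$ restricted to $\Lambda'$. For $x\ne y$,
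\[
G^{\Lambda'}_{xy}=-G^{\Lambda'}_{xx}\sum_{x'\in\Lambda'\setminus\{x\}}H_{xx'}\,G^{\Lambda'\setminus\{x\}}_{x'y}.
\]
The block $G^{\Lambda'}_{xx}$ is the inverse of $H_{xx}$ plus a matrix independent of $H_{xx}$. The norm of an inverse matrix is at most the sum, over the rows, of the inverse distance from that row to the span of the others. Each such distance is the modulus of a conditionally Gaussian variable with variance $J_g(0)/W$. So the average of $\|G^{\Lambda'}_{xx}\|$ over $H_{xx}$ is at most $C_0=C_0(d,W)$. Also $\E\|H_{xx'}\|\le(WJ_g(x-x'))^{1/2}$.

Choose $g_0$ so that $C_0\sum_{x\ne0}(WJ_g(x))^{1/2}e^{2|x|}\le1$ for $g\le g_0$. Induction on $|\Lambda'|$ gives $\E\|G^{\Lambda'}_{xy}\|\le C_0e^{-2|x-y|}$ for all $z$.

The Gaussian decay of $\varrho_i$ implies
\[
\varrho_i(\hat h_i)|G_{ii}|^{-1/2}=\varrho_i(\hat h_i)|H_{ii}-\hat h_i|^{1/2}\le C(1+|h^{(0)}_{ii}|)^{1/2}.
\]
By (\ref{aver}) and H\"older's inequality,
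\[
\E\sum_{\lambda\in B}|P^\lambda_{ii}|^{7/4}|P^\lambda_{jj}|^{1/4}\le C\int_B\big(\E|G_{ij}|\cdot\E|G_{ji}|\big)^{1/4}d^2z\le C|B|e^{-|x_i-x_j|}.
\]
The same bound holds with $i$ and $j$ exchanged. The Cauchy--Schwarz inequality then gives the bound on $Q_B(i,j)$.

Finally, $\sum_{|x_i-x_j|\le r}\mu_\lambda(i)\mu_\lambda(j)\le W(2r+1)^dI(\lambda)$. Suppose that $I(\lambda)\le t$ and $2W(2r+1)^dt\le1$. Since $\mu_\lambda(i)\le|P^\lambda_{ii}|$, we get $\sum_{|x_i-x_j|>r}|P^\lambda_{ii}P^\lambda_{jj}|\ge1/2$. So the expected number of such $\lambda\in B$ is at most
\[
2\sum_{|x_i-x_j|>r}Q_B(i,j)\le C|B|Ne^{-r/2}.
\]
Take the largest admissible integer $r\ge0$. If there is none, the last bound with $r=-1$ counts all eigenvalues in $B$ and suffices. \qed

\section{Appendix}

\begin{lemma}\label{l:diag}
Under (A1)--(A3), for fixed $W$, the random variables $\log|G_{ii}|$ are tight, uniformly in $L$, $i$ and $z\in D_\delta$.
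\end{lemma}
\begin{proof}
The variable $1/G_{ii}=H_{ii}-\hat h_i(z)$ has a bounded density, so $\Prob\{|G_{ii}|>t\}\le Ct^{-2}$. To bound $|G_{ii}|$ from below, we first show that the $i$th column of $G$ is not small near $x_i$.

Put $l_{ik}=\log(1+|x_i-x_k|)$. For $s\in\CC$, let $K(s)$ be the matrix $H-z$ with each $h^{(0)}_{ik}$ multiplied by $e^{sl_{ik}/2}$. The function $\mathcal F(s)=\E\log|\det K(s)|^2$ is subharmonic and depends only on $\Re s$. Hence it is convex on the real line.

By Hadamard's inequality and (A1), $\mathcal F(1)\le CN$. Next, $\E\log|h+a|\ge\E\log|h|$ for a centred complex Gaussian $h$ and any $a\in\CC$. Integrating over the diagonal entries one at a time, we get $\mathcal F(0)\ge-CN$. Therefore $\mathcal F'(0)\le CN$.

The mean of $\log|\det K|^2$ is a smooth function of the variances, and we now compute its derivatives. We have $\det K=K_iv$, where the vector $v$ of cofactors is independent of $K_i$ and proportional to $Ge_i$. As in (\ref{F}),
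\[
\E\big[\log|K_iv|^2\,\big|\,v\big]=\E\log\max\{t_i\sigma_{x_i}(v),\,\eta\,\sigma_{x_i}(v)\}.
\]
Here the expectation on the right is over an exponential variable $\eta$, and $t_i\sigma_{x_i}(v)$ is the squared modulus of the conditional mean of $K_iv$. The derivative of this expression in $\log S_{ik}$ is $e^{-t_i}p_{ik}$, where
\[
p_{ik}=\frac{S_{ik}|G_{ki}|^2}{\sigma_{x_i}(Ge_i)},\qquad\sum_kp_{ik}=1.
\]
Thus $\mathcal F'(0)=\sum_{i,k}l_{ik}\E[e^{-t_i}p_{ik}]$, and $t_i\le C$ by (\ref{mean}). By translation invariance, $\E\sum_kl_{ik}p_{ik}\le C$ for each $i$. So for $r\ge1$, outside an event of probability $C/\log(1+r)$,
\begin{equation}\label{near}
\sum_{k:\,|x_k-x_i|\le r}S_{ik}|G_{ki}|^2\ge\tfrac12\,\sigma_{x_i}(Ge_i).
\end{equation}
Moreover, $1/\sigma_{x_i}(Ge_i)=|K_iv|^2/\sigma_{x_i}(v)$ has bounded mean.

It remains to compare $G_{ki}$ with $G_{ii}$ for $k\ne i$ with $|x_k-x_i|\le r$. Delete the $i$th row of $K$, and denote the remaining columns by $c_1,\dots,c_N\in\CC^{N-1}$. Let $y\ne0$ be a row vector which annihilates all $c_l$ with $l\ne i,k$ and depends only on them. Since $\sum_lc_lG_{li}=0$, we have
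\[
\frac{G_{ki}}{G_{ii}}=-\frac{yc_i}{yc_k}.
\]
Given $y$, the variables $yc_i$ and $yc_k$ are Gaussian. By (A2), their variances differ by a factor of at most $\kappa^r$. As in (\ref{mean}), their means are at most $C$ times their standard deviations. Hence $\E\big|\log|G_{ki}/G_{ii}|\big|\le C(1+r)$. Together with (\ref{near}), this gives
\[
\limsup_{t\to0}\ \sup_{L,i,z}\Prob\{|G_{ii}|<t\}\le\frac C{\log(1+r)}.
\]
Let $r\to\infty$.
\end{proof}

\end{document}
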